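\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\g}{\mathfrak g}
\newcommand{\uu}{\mathfrak u}
\newcommand{\C}{\mathbb C}
\newcommand{\RR}{\mathfrak R}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{Graded Unitarity of Boundary Admissible\\ Affine Vertex Algebras of Type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the simple affine vertex algebra of $\mathfrak{sl}_N$ is graded unitary at every boundary admissible level, for all $N$, as conjectured by Arabi Ardehali, Beem, Lemos and Rastelli. This is the counterpart of Gaiotto's Gram--Schmidt positivity for the four-dimensional Argyres--Douglas theories $D_u(SU(N))$. We also show that positivity determines the underlying filtration uniquely.
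\end{abstract}

\section{Introduction}

Let $U$ be a finite-dimensional complex vector space with a Hermitian form $(\,,\,)$ and a finite increasing filtration $F$. Suppose the form is filtered-nondegenerate in the sense of \cite{E}, that is, nondegenerate on each $F_pU$. Then the Gram--Schmidt process identifies $\gr_pU$ with
\[
U^p:=F_pU\cap(F_{p-1}U)^\perp .
\]
We call $F$ \emph{polarized} if, in addition, $(-1)^p(\,,\,)$ is positive definite on $U^p$ for all $p$. For a graded space we impose this in each weight.

Reflection positivity in supersymmetric field theory predicts that many such Gram--Schmidt forms are definite. Gaiotto \cite{G} made this prediction for Landau--Ginzburg boundary conditions of free hypermultiplets in three dimensions. Etingof \cite{E} proved it for superpotentials in one variable, and in low degrees for several variables. Here we study the prediction for strongly coupled theories in four dimensions, where the filtered space is a vertex algebra \cite{B+}.

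Let $\g$ be a simple Lie algebra with compact form $\mathfrak k$, and let $J^a$ be an orthonormal basis of $i\mathfrak k$ for the normalized invariant form. Put $J^a_m=J^a\otimes t^m$. For $k\in\mathbb R$, let $V^k$ be the universal affine vertex algebra of level $k$, let $V=L_k(\g)$ be its simple quotient, and set $\kappa=k+h^\vee$. Then $V$ has a nondegenerate Hermitian form such that $(\mathbf 1,\mathbf 1)=1$ and $J^a_m$ is adjoint to $J^a_{-m}$.

We consider exhaustive filtrations by graded subspaces with $F_{-1}=0$ and $\mathbf 1\in F_0$. Such a filtration is \emph{good} if for $v\in F_p$ we have
\[
v_{(m)}F_q\subset F_{p+q}\quad(m<0),\qquad v_{(m)}F_q\subset F_{p+q-1}\quad(m\ge0).
\]
In our setting, \emph{graded unitarity} in the sense of \cite{ABLR} amounts to a good polarized filtration with $F_0=\C\mathbf 1$, such that the currents and the conformal vector lie in $F_1$.

Now let $\g=\mathfrak{sl}_N$. For $2\le j\le N$ choose a $\g$-invariant \emph{Casimir vector} $W_j\in V^k$ of weight $j$ with PBW symbol $\operatorname{tr}(J_{-1}^j)$. Give the currents degree $1$ and $W_j$ degree $j-1$, and let derivatives preserve degrees. Let $\RR_p$ be the span of the normally ordered monomials of degree at most $p$. The level is \emph{boundary admissible} if $\kappa=N/u$ for a positive integer $u$ prime to $N$. In this case $V$ is attached to the Argyres--Douglas theory $D_u(SU(N))$ \cite{XYY}, and Arabi Ardehali, Beem, Lemos and Rastelli \cite{ABLR} were led to the following conjecture.

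\begin{Conjecture}\label{conj}
At every boundary admissible level, the filtration $\RR$ of $L_k(\mathfrak{sl}_N)$ is good and polarized.
\end{Conjecture}

Using signs of determinants, they showed that for $N=2,3$ no other level can have this property. Further necessary conditions of this kind appear in \cite{BK,Kul}. In the positive direction, Beem and Garner \cite{BG} proved graded unitarity for the vertex algebras of Lagrangian gauge theories. For $N\ge4$, even the goodness of $\RR$ was left open in \cite{ABLR}.

We prove two results. Call a filtration \emph{adapted} if $J^a_mF_p\subset F_p$ for $m\ge0$ and $J^a_mF_p\subset F_{p+1}$ for $m<0$. A good filtration with the currents in $F_1$ is adapted.

\begin{Theorem}\label{t1}
For every simple $\g$ and every real $k$, the space $L_k(\g)$ has exactly one adapted polarized filtration.
\end{Theorem}

We call this filtration \emph{canonical}. Theorem \ref{t1} is proved in Section \ref{s2} by an explicit recursion. Our main result is the following.

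\begin{Theorem}\label{t2}
Conjecture \ref{conj} holds for all $N$ and $u$.
\end{Theorem}

Theorem \ref{t2} is proved in Section \ref{s3}. The task is to show that $\RR$ is the canonical filtration. We transfer this question to a simple module over a rational Cherednik algebra. At a boundary admissible level this module has minimal support. Wall-crossing and Haiman's $n!$ theorem show that any discrepancy between the two filtrations would force a larger support.

\begin{Remark}\quad
\begin{itemize}
\item[(1)] It is asked in \cite{ABLR} whether graded unitarity determines the filtration. Theorem \ref{t1} answers this for all affine vertex algebras. We do not prove goodness outside type $A$, and we do not treat $W$-algebras.
\item[(2)] The canonical filtration is modelled on the Hodge filtrations of Schmid and Vilonen \cite{SV}. Following a filtration across Jantzen walls is a method of Davis and Vilonen \cite{DV}, although we use no Hodge modules. For finite-dimensional Cherednik modules, Proposition \ref{gen} below is close to generation theorems of Oblomkov--Yun \cite{OY} and Ma \cite{Ma}.
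\end{itemize}
\end{Remark}

\section{Proof of Theorem \ref{t1}}\label{s2}

\subsection{The Kostant complex}

Let $\uu=t\g[t]$. For $M=V^k$ or $M=V$ put $C^j=M\otimes\bigwedge^j\uu^*$, using the restricted dual. The vector $\psi^a_m$ dual to $J^a_m$ has weight $m$, and we declare the monomials in these vectors orthonormal. Write $\iota^a_m$ for the contraction and $d_0$ for the differential of $\bigwedge\uu^*$. The Chevalley--Eilenberg differential and its adjoint are
\[
d=\sum_{a,\,m>0}J^a_m\psi^a_m+d_0,\qquad \partial=\sum_{a,\,m>0}J^a_{-m}\iota^a_m+d_0^*.
\]
Let $C^\bullet_{h,\mu}$ be the part of weight $h$ and $\g$-isotypic type $\mu$. On it we have
\begin{equation}\label{lap}
d\partial+\partial d=c,\qquad c:=\kappa h-\tfrac12(\mu,\mu+2\rho).
\end{equation}
For $M=V$ and positive integer $k$ this is Garland's identity; see \cite[Section 3.4]{Kum}. For $M=V^k$ both sides are polynomial in $k$, and $V^k=V$ in weights $\le h$ for integers $k\ge h$. So \eqref{lap} holds for all $k$.

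A filtration of $M$ induces one of $C^\bullet$, with $\bigwedge\uu^*$ in degree $0$. If it is adapted, then $dF_p\subset F_p$ and $\partial F_p\subset F_{p+1}$.

\subsection{The inductive step}

\begin{Lemma}\label{step}
Let $M\xrightarrow{d}U\xrightarrow{d}U'$ be a complex of finite-dimensional spaces with nondegenerate Hermitian forms, with $d$ injective on $M$, and let $\partial$ be the adjoint of $d$. Assume that $\partial d=c$ on $M$ and $d\partial+\partial d=c$ on $U$, where $c\in\mathbb R$. Let $U$ and $U'$ have polarized filtrations with $dF_pU\subset F_pU'$ and $\partial F_pU'\subset F_{p+1}U$. Put
\[
F^{\min}_pM=\partial F_{p-1}U,\qquad F^{\max}_pM=d^{-1}(F_pU).
\]
Then $F^{\min}\subset F^{\max}$, and exactly one polarized filtration lies between them. It equals $F^{\max}$ if $c\ge0$ and $F^{\min}$ if $c\le0$.
\end{Lemma}

\begin{proof}
Multiply the forms on $U^p$ and $U'^p$ by $(-1)^p$ to make them positive definite. Norms and stars will refer to these new forms. By the assumptions on the filtrations, $d\colon U\to U'$ equals $\alpha+\beta$, with $\alpha$ of degree $0$ and $\beta$ of degree $-1$. Then $\partial=\alpha^*-\beta^*$. So the operator $P=d\partial=c-\partial d$ on $U$ is
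\[
P=H+B-B^*,\qquad H=c-\alpha^*\alpha+\beta^*\beta,\qquad B=\beta^*\alpha .
\]
The degree $1$ part of $d\partial d=cd$ gives $\alpha B=0$, hence $B^2=0$. The parts of $P^2=cP$ of degrees $1$ and $0$ give
\[
HB+BH=cB,\qquad H^2-cH=BB^*+B^*B.
\]
Thus $U$ is the orthogonal sum of the $H$-stable graded subspaces $\im B$, $\im B^*$ and $K=\ker B\cap\ker B^*$.

Choose an orthonormal basis of $\im B$ consisting of homogeneous eigenvectors of $H$. Let $x$ be one of them, of degree $p$ and eigenvalue $\theta$. Since $\alpha x=0$, we have $\theta\ge c$. Also $\gamma^2:=\theta(\theta-c)=\|B^*x\|^2>0$. Hence $\theta>0$. The vectors $y=B^*x/\gamma$ form an orthonormal basis of $\im B^*$. Here $y$ has degree $p-1$, and
\[
Px=\theta x-\gamma y,\qquad Py=(\gamma/\theta)Px .
\]
On $K$ we have $P=H$ and $H^2=cH$. Choose a homogeneous orthonormal basis of $PK$. Its vectors $z$ satisfy $Pz=cz$, and there are none if $c=0$.

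The map $\partial\colon U\to M$ is onto, has kernel $\ker P$, and satisfies $(\partial v,\partial w)=(v,Pw)$. So the vectors $\partial x$ and $\partial z$ form an orthogonal basis of $M$, with
\[
(\partial x,\partial x)=(-1)^{\deg x}\theta,\qquad(\partial z,\partial z)=(-1)^{\deg z}c.
\]
This basis splits both filtrations. The vector $\partial x$ has degree $\deg x$ for both. The vector $\partial z$ has degree $\deg z$ for $F^{\max}$ and $\deg z+1$ for $F^{\min}$. This proves everything except uniqueness.

Let $X_p$ be the span of the $\partial z$ with $\deg z=p$. An intermediate filtration has the form $F_p=F^{\min}_p\oplus Y_p$ with $Y_p\subset X_p$. Then $Y_p\subset F_p\cap F_{p-1}^\perp$, while the orthogonal complement of $Y_p$ in $X_p$ lies in $F_{p+1}\cap F_p^\perp$. If $F$ is polarized, this forces $Y_p=X_p$ when $c>0$, and $Y_p=0$ when $c<0$.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}

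We use induction on the weight $h$. The filtration is prescribed for $h=0$. For $h>0$, the spaces $C^1_{h,\mu}$ and $C^2_{h,\mu}$ involve only lower weights of $V$, so they are already polarized. The map $d$ is injective on $V_{h,\mu}$ because $V$ is simple. A $\g$-stable extension of the filtration to weight $h$ is adapted exactly when it lies between $F^{\min}$ and $F^{\max}$. So Lemma \ref{step} completes the proof. \qed

\medskip

Write $\bar d$ and $\bar\partial$ for the induced differentials on $\gr C^\bullet$, of degrees $0$ and $1$.

\begin{Corollary}\label{van}
For the canonical filtration, $(\gr C^\bullet_{h,\mu},\bar d)$ is exact if $c>0$, and $(\gr C^\bullet_{h,\mu},\bar\partial)$ is exact if $c<0$.
\end{Corollary}

\begin{proof}
Write $d=\alpha+\beta$ as above, now on the whole complex. Then $\bar d=\alpha$ and $\bar\partial=-\beta^*$. The degree $0$ part of \eqref{lap} is $(\alpha\alpha^*+\alpha^*\alpha)-(\beta\beta^*+\beta^*\beta)=c$. So the relevant Laplacian is positive definite.
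\end{proof}

\section{Proof of Theorem \ref{t2}}\label{s3}

\subsection{Cherednik algebras}

Let $\mathbb H$ be the $\C[\xi]$-algebra generated by $S_n$, commuting elements $t_1,\dots,t_n$ and commuting elements $y_1,\dots,y_n$. Both families are permuted by $S_n$, and
\begin{equation}\label{rel}
[t_i,y_i]=\xi+\sum_{j\ne i}(ij),\qquad[t_j,y_i]=-(ij)\quad(i\ne j).
\end{equation}
We give $y_i$ weight $1$ and $t_i$ weight $-1$. For a partition $\lambda$ of $n$, let $S^\lambda$ be the irreducible $S_n$-module and $\lambda'$ the transpose of $\lambda$. The element $\sum_{i<j}(ij)$ acts on $S^\lambda$ by the sum of the contents, $\ct\lambda$. This number is strictly increasing for the dominance order $\trianglerighteq$.

Let $\Delta(\lambda)=\C[\xi,y]\otimes S^\lambda$ be the standard module, in which $S^\lambda$ has weight $0$ and is killed by the $t_i$. It has a contravariant form for which $t_i$ is adjoint to $y_i$. Let $L_s(\lambda)$ be its simple quotient at $\xi=s$.

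For a subquotient $M$ of $\Delta(\lambda)\otimes\C(\xi)$ put $C^j=M\otimes\bigwedge^j\C^n$, where the basis vectors $\psi_i$ have weight $1$. Let $d=\sum t_i\psi_i$ and $\partial=\sum y_i\iota_i$. On $M_h$ we have $\sum y_it_i=\xi h+\ct\lambda-\sum_{i<j}(ij)$, and on $\bigwedge\C^n$ we have $(\psi_i-\psi_j)(\iota_i-\iota_j)=1-(ij)$. Hence, on the part $C^\bullet_{h,\nu}$ of weight $h$ and type $S^\nu$,
\begin{equation}\label{lap2}
d\partial+\partial d=c(\xi):=\xi h-\ct\nu+\ct\lambda .
\end{equation}

Call a filtration \emph{adapted} if it is preserved by $S_n$ and the $t_i$, and $y_iF_p\subset F_{p+1}$. For real $s$, Section \ref{s2} applies verbatim to $L_s(\lambda)$. It gives a canonical filtration, with $S^\lambda$ in degree $0$, which satisfies Corollary \ref{van}.

Canonical filtrations can be recognized by counting dimensions. Put
\[
a_{h,\nu}(T)=\sum_{j,p}(-1)^jT^p\dim\gr_pC^j_{h,\nu},\qquad
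b_{h,\nu}(T)=\sum_{j,p}(-1)^jT^{p+j}\dim\gr_pC^j_{h,\nu}.
\]

\begin{Lemma}\label{mom}
Let $s>0$, and let $M$ be as above, of finite length and killed by a power of $\xi-s$. Suppose $M$ has an adapted filtration such that, for $h\le h_0$,
\[
a'_{h,\nu}(1)=0\ \text{ if }c(s)>0,\qquad b'_{h,\nu}(1)=0\ \text{ if }c(s)<0 .
\]
Then in weights $\le h_0$ the filtration induced on each factor of a composition series is a shift of the canonical one. In particular, Corollary \ref{van} holds for $M$ in these weights.
\end{Lemma}

\begin{proof}
The lowest weight space of a factor is irreducible under $S_n$, which fixes the shift. Suppose the claim holds in weights $<h$, and consider a factor whose lowest weight is less than $h$. On its $(h,\nu)$-part the filtration lies between $F^{\min}$ and $F^{\max}$. These coincide if $c(s)=0$.

If $c(s)>0$, the canonical filtration is $F^{\max}$, and it has $a_{h,\nu}=0$. Any smaller filtration of $C^0_{h,\nu}$ has strictly larger $\sum_pp\dim\gr_p$, while the terms with $j>0$ are unchanged. So each factor makes a nonnegative contribution to $a'_{h,\nu}(1)$, which vanishes only if its filtration is canonical. The case $c(s)<0$ is the same, with $F^{\min}$ and $b_{h,\nu}$ and the opposite inequality.
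\end{proof}

\subsection{Wall-crossing}

Let $\nabla(\lambda)\supset\Delta(\lambda)$ be the dual lattice for the contravariant form. We identify it with $\C[\xi]\otimes(\C[y]\otimes S^\lambda)^*$ and filter it by the degree in $\xi$. This filtration is adapted. The quotient $\nabla/\Delta$ is the direct sum of its parts $Q_s(\lambda)$ supported at $\xi=s$, and only finitely many of them are nonzero in a given weight. Define
\[
\Lambda^s=\ker\Big(\nabla\to\bigoplus_{s'>s}Q_{s'}\Big),\qquad
\Lambda^{s-}=\ker\Big(\nabla\to\bigoplus_{s'\ge s}Q_{s'}\Big),
\]
where $s'$ is real. These lattices get the filtration induced from $\nabla$. Their fibres $\Lambda/(\xi-s)\Lambda$, and the module $Q_s=\Lambda^s/\Lambda^{s-}$, get the quotient filtrations.

For each of these lattices, $\gr\Lambda$ is free over $\C[\xi]$, and every fibre has associated graded $\gr\Lambda/\xi\gr\Lambda$. In each weight and type, choose a basis of $\Lambda$ with linearly independent leading coefficients. Computing the degree of its determinant shows that $\sum_pp\dim\gr_p$ for the fibre equals the length of $\nabla/\Lambda$.

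\begin{Lemma}\label{wall}
Let $s>0$. The fibres of $\Lambda^s(\lambda)$ and $\Lambda^{s-}(\lambda)$ at $s$, and the module $Q_s(\lambda)$, have composition series whose factors carry shifted canonical filtrations. The factors of $Q_s(\lambda)$ are modules $L_s(\nu)$ with $\ct\nu>\ct\lambda$.
\end{Lemma}

\begin{proof}
By \eqref{lap2}, a factor $L_s(\nu)$ has lowest weight $(\ct\nu-\ct\lambda)/s$. This gives finite length. It also gives the last claim, since $Q_s$ vanishes in weight $0$.

Fix $\nu$ and $h>0$, and let $r_j$ be the rank of $C^j_{h,\nu}(\Delta)$. By \eqref{lap2}, $\sum(-1)^jr_j=0$. In weight $m$, the leading term of the contravariant form is $\xi^m$ times a definite form. So $C^j_{h,\nu}(\nabla/\Delta)$ has length $(h-j)r_j$, and this complex has Euler characteristic $-\sum(-1)^jjr_j$. By \eqref{lap2} again, only the summand supported at the root of $c(\xi)$ contributes.

If $c(s)>0$, this root is less than $s$, so $a'_{h,\nu}(1)=0$ for both fibres. If $c(s)<0$, it is greater than $s$, so $b'_{h,\nu}(1)=0$. Thus Lemma \ref{mom} applies to both fibres. Consequently $a_{h,\nu}$, respectively $b_{h,\nu}$, vanishes identically for them. The corresponding polynomial for $Q_s$ is the difference of the two divided by $1-T$. So Lemma \ref{mom} applies to $Q_s$ as well.
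\end{proof}

\subsection{The limiting lattice}

Put $B(\lambda)=\gr\Lambda^0(\lambda)/\xi\gr\Lambda^0(\lambda)$. This is a module over $\C[t,y]\rtimes S_n$. In any bounded range of weights, $\Lambda^0=\Lambda^s$ for small $s>0$. So Lemma \ref{wall} and Corollary \ref{van} give the following properties.
\begin{itemize}
\item[(i)] The weight $0$ part is $S^\lambda$. In positive weights, the $\bar d$-cohomology contains only types $\nu$ with $\ct\nu>\ct\lambda$.
\item[(ii)] The $\bar\partial$-homology contains only types $\nu$ with $\ct\nu\le\ct\lambda$.
\end{itemize}
Write $p_m=\sum_it_i^m$.

\begin{Proposition}\label{div}
Every nonzero homogeneous $\Phi\in\C[p_1,\dots,p_{\lambda_1}]$ acts surjectively on $B(\lambda)$.
\end{Proposition}

\begin{proof}
We show that $\Phi$ is injective on the graded dual $I$ of $B(\lambda)$. We place $I$ in weights $\ge0$, so that $t_i$ now raises the weight and $y_i$ lowers it. Property (i) then describes the Koszul homology of $I$ for the $t_i$, and (ii) describes its Koszul cohomology for the $y_i$.

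\emph{These properties determine $I$.} Let $I'$ be another module in weights $\ge0$ satisfying them. By the Koszul resolution, weight-preserving homomorphisms $I\to I'$ form $H^0$ of the complex
\[
\prod_{h\ge0}\Hom_{S_n}\Big(\big(I\otimes\textstyle\bigwedge\C^n\big)_h,\ \big(I'\otimes\bigwedge\C^n\big)_h\Big),
\]
where the first exterior factor belongs to the $t_i$ and the second to the $y_i$. The terms of the differential in which $t_i$ acts on $I$, or $y_i$ acts on $I'$, preserve $h$. The other terms raise $h$ by one. By (i) for $I$ and (ii) for $I'$, the graded pieces with $h>0$ are acyclic. Hence restriction to weight $0$ gives $\Hom(I,I')=\operatorname{End}_{S_n}(S^\lambda)=\C$. The same holds for any pair of such modules, so $I\cong I'$.

\emph{A model for $I$.} Let $X$ be the Hilbert scheme of $n$ points in the $(t,y)$-plane, and let $\mathcal P$ be the direct image of the structure sheaf of the isospectral Hilbert scheme. Our grading defines a $\C^*$-action on $X$ with isolated fixed points $x_\lambda$. We use the following facts \cite{GP,H1,H2,N}.
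\begin{itemize}
\item $\mathcal P$ is a vector bundle, and $(t_i)$ and $(y_i)$ are regular sequences on it.
\item The fibre $R$ of $\mathcal P$ at $x_\lambda$ has lowest weight space $S^\lambda$. Moreover $R/tR\cong\Ind_{S_\lambda}^{S_n}1$ and $R/yR\cong\Ind_{S_{\lambda'}}^{S_n}1$.
\item The two Bia{\l}ynicki-Birula cells $Y_\lambda,Z_\lambda\cong\C^n$ meet transversally at $x_\lambda$, and the coordinates on $Y_\lambda$ have positive weights. The closures of the $Z_\lambda$ are the components of the locus of subschemes supported on the line $t=0$. A general point of $Z_\lambda$ is a union of curvilinear schemes of lengths $\lambda_1,\lambda_2,\dots$ transversal to this line. The same holds for $Y_\lambda$, with the line $y=0$ and the partition $\lambda'$.
\end{itemize}
Put $I'=\Gamma(Y_\lambda,\mathcal P|_{Y_\lambda})$, shifted to have lowest weight $0$. The action contracts $Y_\lambda$ to $x_\lambda$, so Koszul homology can be computed near $x_\lambda$. By the second fact, the homology for the $t_i$ has only types $\nu\trianglerighteq\lambda$, and the homology for the $y_i$ has only types $\nu\trianglerighteq\lambda'$. Passing from homology to cohomology twists by the sign character, which gives (ii).

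For (i), it remains to see that type $\lambda$ occurs only once. Let $\mathcal G=\Hom_{S_n}(S^\lambda,\mathcal P/t\mathcal P)$, a Cohen--Macaulay sheaf of dimension $n$. Over a general point of $Z_\nu$, the isospectral scheme is smooth and the $t_i$ are part of a coordinate system. So there $\mathcal P/t\mathcal P$ is a vector bundle on $Z_\nu$ with fibre $\Ind_{S_\nu}^{S_n}1$. It follows that $x_\lambda\in\overline{Z_\nu}$ only if $\nu\trianglerighteq\lambda$, and that $Z_\nu\subset\operatorname{supp}\mathcal G$ only if $\lambda\trianglerighteq\nu$.

Thus near $x_\lambda$ the sheaf $\mathcal G$ is supported on the smooth variety $Z_\lambda$ and has generic length one. Being Cohen--Macaulay, it is a line bundle on $Z_\lambda$. By transversality, its derived restriction to $Y_\lambda$ is one-dimensional. This proves (i).

Hence $I\cong I'$ is free over $\C[Y_\lambda]$, and $\Phi$ acts as a function on $Y_\lambda$. A general subscheme in $Y_\lambda$ is supported at $\lambda_1$ arbitrary points of the line $y=0$. So $p_1,\dots,p_{\lambda_1}$ are algebraically independent on $Y_\lambda$, and this function is nonzero.
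\end{proof}

\subsection{Modules of minimal support}

From now on $\g=\mathfrak{sl}_N$ and $\kappa=N/u$. Let $n=Nr$, let $\tau=(r^N)$ be the rectangle with $N$ rows, and put $L=L_\kappa(\tau)$. After twisting by the sign character, $L$ becomes the module usually denoted by $L_{u/N}((N^r))$. We need two known facts about it.
\begin{itemize}
\item Its support as a $\C[y]$-module has dimension $r$ \cite{Wi,EGL}.
\item Its class in the Grothendieck group is $\sum_\nu m_\nu[\Delta_\kappa(\nu)]$, where $\sum_\nu m_\nu s_{\nu'}=e_r(x_1^N,x_2^N,\dots)$ \cite[Theorem 1.4]{EGL}.
\end{itemize}
Here $s_\nu$ and $e_r$ are the Schur and elementary symmetric functions. By the dual Cauchy identity, the second fact says that
\begin{equation}\label{cox}
m_\nu=s_\nu(g_0),
\end{equation}
where $g_0\in SL_N$ is a Coxeter element, so that $\det(1+xg_0)=1+x^N$.

The fibre of $\Lambda^0(\tau)$ at $\kappa$ is the standard module $\Delta_\kappa(\tau)$. Denote its filtration by $F^0$.

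\begin{Proposition}\label{gen}
The canonical filtration of $L$ is the image of $F^0$.
\end{Proposition}

\begin{proof}
The support of $L$ has dimension $r$, and the contravariant form exchanges $t_i$ and $y_i$. So some nonzero homogeneous $\Phi\in\C[p_1,\dots,p_{r+1}]$ kills $L$. Call a filtered module \emph{divisible} if $\Phi F_p=F_p$ for all $p$. This property is preserved by quotients and extensions.

Suppose $\ct\lambda>\ct\tau$. Then $\lambda_1>r$, since otherwise $\tau\trianglerighteq\lambda$. So $\Lambda^0(\lambda)$ is divisible, by Proposition \ref{div} and induction on $p$.

We claim that $L_s(\lambda)$ is divisible for all such $\lambda$ and all $s>0$. We use descending induction on $\ct\lambda$. The quotient $\Lambda^{s-}(\lambda)/\Lambda^0(\lambda)$ is an iterated extension of the $Q_{s'}(\lambda)$ with $0<s'<s$, and only finitely many of them occur in each weight. By Lemma \ref{wall} and the induction hypothesis, this quotient is divisible. Hence so is $\Lambda^{s-}(\lambda)$. By Lemma \ref{wall}, the canonical filtration of $L_s(\lambda)$ is the quotient filtration from $\Lambda^{s-}(\lambda)$. This proves the claim.

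The same argument now shows that $\Lambda^{\kappa-}(\tau)/\Lambda^0(\tau)$ is divisible. That is,
\[
F_p\Lambda^{\kappa-}(\tau)=\Phi F_p\Lambda^{\kappa-}(\tau)+F_p\Lambda^0(\tau).
\]
Projecting to $L$, where $\Phi$ acts by zero, gives the result.
\end{proof}

\subsection{The Casimir filtration}

Define a filtration $G$ of $V^k$ by induction on the weight. Put $\mathbf 1$ in degree $0$. In positive weights, take $F^{\max}$ on the $\g$-invariants and $F^{\min}$ on all other isotypic components. The inclusion $F^{\min}\subset F^{\max}$ follows from \eqref{lap}, so $G$ is adapted. Since $\kappa\ne0$, induction also gives $G_{-1}=0$ and $G_0=\C\mathbf 1$.

Let $A=\operatorname{Sym}(t^{-1}\g[t^{-1}])$ and $\mathcal B=\gr^GV^k$. By construction, $\mathcal B$ is generated over $A$ by $\g$-invariants, and $\mathcal B^{\g[t]}=\C\mathbf 1$.

\begin{Proposition}\label{cas}
The filtration $G$ is good, and it equals $\RR$.
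\end{Proposition}

\begin{proof}
First, any endomorphism $\sigma$ of $\mathcal B$ of positive degree which commutes with $A$ and $\g[t]$ is zero. Indeed, let $b$ be a $\g$-invariant generator, and suppose $\sigma$ vanishes in lower weights. Then $\sigma b$ is $\g[t]$-invariant of positive degree, so $\sigma b=0$.

Say that $v$ has \emph{order} $p$ if $v_{(m)}$ raises $G$ by at most $p$ for all $m$, and by at most $p-1$ for $m\ge0$. By the formula for the modes of a normally ordered product, if $v$ has order $p$ then $J^a_{-l}v$ has order $p+1$. In particular, every vector has some order.

We prove by induction on the weight that each $v\in G_p$ has order $p$. We may assume that $v$ is $\g$-invariant of positive weight, so $p\ge1$. By induction, the commutator
\[
[J^a_l,v_{(m)}]=\sum_{i\ge1}\binom li(J^a_iv)_{(l+m-i)}
\]
has degree at most $p$, and at most $p-1$ if $l,m\ge0$. Suppose $v_{(m)}$ has degree at most $e$, where either $e>p$, or $e=p$ and $m\ge0$. Then its symbol of degree $e$ commutes with $A$ and $\g[t]$, so it vanishes. Thus $G$ is good. In particular, $\mathcal B$ is a commutative algebra on which $\g[t]$ acts by derivations.

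Now identify $A$ with the PBW associated graded of $V^k$. Let $z_{j,m}\in A$ be the symbol of $L_{-1}^mW_j$. These symbols are $\g[t]$-invariant and generate a polynomial ring $\mathcal Z$. By \cite[Appendix]{Mu}, $A$ is free over $\mathcal Z$, and the ring $\bar A=A/\mathcal Z_+A$ of arcs of the nilpotent cone is a domain. The regular arcs form a dense $SL_N[[t]]$-orbit, so $\bar A^{\g[t]}=\C$.

For $l>0$, the vector $J^a_lL_{-1}^mW_j$ has PBW degree at most $j-1$. Hence $L_{-1}^mW_j\in G_{j-1}$. Sending a variable $w_{j,m}$ to the class of this vector defines a homomorphism
\[
\pi\colon\bar A[w_{j,m}]\to\mathcal B .
\]
Each $J^a_l$ with $l>0$ lifts to a derivation of the source which maps the $w_{j,m}$ into $\bar A$, and so commutes with all $\partial/\partial w_{j,m}$. It suffices to show that $\pi$ is bijective. Its source and target are isomorphic $\g$-modules in each weight.

Let $f\ne0$ be a homogeneous element of $\ker\pi$ of minimal weight $h$. In weight $h$, the map $\pi$ is onto, hence bijective, on the nontrivial isotypic components. So $f$ is $\g$-invariant. By minimality it is killed by the lifted derivations, and then so are its partial derivatives. These have lower weight, so they are constants. Since $\bar A^{\g[t]}=\C$, we may rescale so that $f=w_{j,m}+f_0$ with $f_0\in\bar A$ of degree $j-1$.

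This gives a $\g$-invariant vector $v\in G_{j-2}$ with PBW symbol $z_{j,m}$. For $l>0$, the vectors $J^a_lv$ lie in $G_{j-2}$ and have PBW degree at most $j-1$. As $\pi$ is injective in lower weights, their PBW symbols of degree $j-1$ lie in $\mathcal Z_+A$. But $\kappa hv=\sum J^a_{-l}J^a_lv$ by \eqref{lap}. Therefore $z_{j,m}\in A_+\mathcal Z_+$, which contradicts the freeness of $A$ over $\mathcal Z$.
\end{proof}

\subsection{From affine modules to Cherednik modules}

Let $E=(\C^N)^{\otimes n}\otimes\C[t_1,\dots,t_n]$. An element $X\otimes t^l$ of $\g[t]$ acts on $E$ by $\sum_iX^{(i)}t_i^l$, and $S_n$ permutes the tensor factors and the variables simultaneously. For a nonnegatively graded $\g[t]$-module $M$, let $\cS(M)_h$ be the space of $\g[t]$-maps $\phi\colon E\to M$ sending polynomials of degree $e$ to $M_{h-e}$. Then $S_n$ and the $t_i$ act on $\cS(M)=\bigoplus_h\cS(M)_h$ by precomposition.

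For $M=V^k$ or $M=V$, put
\begin{equation}\label{suz}
(y_i\phi)(f)=\phi\Big(\kappa\frac{\partial f}{\partial t_i}+\sum_{j\ne i}\frac{\Pi_{ij}f-(ij)f}{t_i-t_j}\Big)+\sum_{a,\,m\ge0}J^a_{-m-1}\,\phi\big(J^{a(i)}t_i^mf\big),
\end{equation}
where $\Pi_{ij}$ permutes the tensor factors only. This makes $\cS(M)$ an $\mathbb H$-module with $\xi=\kappa$. The construction is dual to Suzuki's functor \cite{Su,VV}.

To verify this directly, note that the two terms of \eqref{suz} fail to commute with $X\otimes t^l$ by opposite amounts, namely
\[
\mp\phi\Big(\kappa l\,t_i^{l-1}X^{(i)}f+\sum_{j\ne i}\frac{t_i^l-t_j^l}{t_i-t_j}\big(X^{(j)}-X^{(i)}\big)\Pi_{ij}f\Big).
\]
The relations \eqref{rel} are immediate, and they imply that $[y_i,y_j]$ commutes with all $t_l$. So it suffices to check $[y_i,y_j]=0$ on constant $f$. There it follows from $\sum_{a,b}(X,[J^a,J^b])J^{a(i)}J^{b(j)}=\Pi_{ij}(X^{(i)}-X^{(j)})$.

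By \eqref{suz}, an adapted filtration $F$ of $M$ gives an adapted filtration $\cS(F_pM)$ of $\cS(M)$.

\begin{Lemma}\label{exact}
Fix $h_0$ and a $\g$-type $\mu$. For large $r$ and all $j>0$, the homology $H_j(\uu,E)$ does not contain $\mu$ in degrees $\le h_0$.
\end{Lemma}

\begin{proof}
Make the monomial basis of $E$ orthonormal, and consider the part of $E\otimes\bigwedge\uu$ of type $\mu$ and degree $\le h_0$. Its boundary map is $\delta+O(1)$ as $r\to\infty$. Here $\delta=\sum X_\alpha\iota_\alpha$, with $X_\alpha=\sum_iJ^{a(i)}t_i^m$ for $\alpha=(a,m)$. We have
\[
\delta\delta^*+\delta^*\delta=\sum X_\alpha X_\alpha^*+\sum[X_\alpha^*,X_\beta]\,\iota_\alpha^*\iota_\beta .
\]
For $\beta=(b,l)$, the commutator has the form $\sum_iD^{(i)}$, where $D$ is a fixed operator on $\C^N[t]$. Its compression to the constants is $\delta_{ml}J^aJ^b$, which is $\delta_{\alpha\beta}/N$ plus an element of $\g$.

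The scalar contributes $r\delta_{\alpha\beta}$. The element of $\g$ contributes $O(1)$, because the type is fixed. The rest of $D$ has zero compression to the constants. It contributes $O(\sqrt r)$, because a monomial involves at most $h_0$ variables. Thus $\delta\delta^*+\delta^*\delta\ge jr-O(\sqrt r)$ on $j$-chains, and there are no harmonic chains for $j>0$.
\end{proof}

Hence, for fixed $h_0$ and large $r$, the functor $\cS$ is exact in weights $\le h_0$ on graded $\g[t]$-subquotients of $V$.

By Schur--Weyl duality, $\cS(V)_0=S^\tau$. Since $V^{\uu}=\C\mathbf 1$, no vector of positive weight in $\cS(V)$ is killed by all the $t_i$. So $\cS(V)_0$ generates a copy of $L$. Let $F$ denote the canonical filtrations of both $V$ and $L$.

\begin{Proposition}\label{bridge}
Fix $h_0$. For large $r$, we have $\cS(V)=L$ and $\cS(F_pV)=F_pL$ in weights $\le h_0$.
\end{Proposition}

\begin{proof}
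We compute modulo $q^{h_0+1}$, with $q$ counting weights and $T$ counting filtration degrees. Let $\chi(q,T)$ be the $SL_N$-character of $\gr V$. Put
\[
D_T=\prod_{m\ge1}\det\nolimits_{\g}(1-Tq^m\operatorname{Ad}g),\qquad\mathbf a_V=\chi D_1,\qquad\mathbf b_V=\chi D_T .
\]
By Corollary \ref{van}, $\mathbf a_V$ contains only terms $q^h\chi_\mu$ with $c\le0$, and $\mathbf b_V$ contains only terms with $c\ge0$.

For large $r$, each relevant type $\mu$ corresponds to a partition $\nu$ of $n$ with $N$ rows, all of length $r+O(1)$. We have $\frac12(\mu,\mu+2\rho)=\ct\nu-\ct\tau$, so the scalars \eqref{lap} and \eqref{lap2} agree. Let $\mathbf a$ be obtained from $\mathbf a_V$ by replacing each $\chi_\mu$ by $s_\nu$. By Lemma \ref{exact} and Schur--Weyl duality, the Frobenius characteristic of $\gr\cS(V)$ is the plethysm $\mathbf a[X/(1-q)]$. So the Euler characteristics of its $\bar d$- and $\bar\partial$-complexes are
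\[
\mathbf a\qquad\text{and}\qquad\mathbf b=\mathbf a\Big[X\,\frac{1-qT}{1-q}\Big].
\]

The character formula at boundary admissible level \cite{KW}, followed by Kostant's form of the Macdonald identity \cite{Ko}, gives
\[
\mathbf a_V|_{T=1}=\prod_{m\ge1}\det\nolimits_{\g}(1-q^{um}\operatorname{Ad}g)=\sum_\mu\chi_\mu(g_0)\,q^{(\mu,\mu+2\rho)/2\kappa}\chi_\mu .
\]
Comparing with \eqref{cox}, we see that $\cS(V)$ and $L$ have the same character in weights $\le h_0$. So they coincide there.

It remains to check the hypotheses of Lemma \ref{mom}. The one for $\mathbf a$ is clear. Let primes denote $T$-derivatives, and evaluate at $T=1$. Then
\[
\mathbf b'=\mathbf a'-\sum_{m\ge1}\frac{q^m}{1-q^m}\,p_mp_m^\perp\mathbf a,\qquad
\mathbf b_V'=\mathbf a_V'-\sum_{m\ge1}\frac{q^m}{1-q^m}\,(p_mp_{-m}-1)\mathbf a_V .
\]
In the first formula $p_m$ is the power sum symmetric function and $p_m^\perp$ is its adjoint. In the second, $p_{\pm m}=\operatorname{tr}g^{\pm m}$. We must show that $\mathbf b'$ has no terms with $c<0$.

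By the Murnaghan--Nakayama rule, a partition $\nu$ occurring in $\mathbf b'$ differs from $\tau$ by a bounded number of boxes. If it has $e>0$ boxes below row $N$, then $\ct\nu-\ct\tau=-er+O(1)$, so $c>0$.

The remaining terms are read off by restricting to $SL_N$. There $p_m^\perp$ becomes multiplication by $p_{-m}$, since all $N$ rows of the partitions in $\mathbf a$ are longer than $h_0$. Thus
\[
\mathbf b'|_{SL_N}=\mathbf b_V'-\sum_{m\ge1}\frac{q^m}{1-q^m}\,\mathbf a_V|_{T=1}.
\]
All terms of $\mathbf a_V|_{T=1}$ have $c=0$, and multiplication by $q$ increases $c$. So all terms on the right have $c\ge0$.
\end{proof}

\subsection{Proof of Theorem \ref{t2}}

By Proposition \ref{cas}, the filtration $\RR$ of $V$ is the image of $G$, so it is good. We show that it equals the canonical filtration $F$, which is polarized. Since $F$ is adapted and equals $F^{\max}$ on $\g$-invariants of positive weight, induction on the weight gives $\RR_p\subset F_p$.

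We claim that the natural map $\Delta_\kappa(\tau)\to\cS(V^k)$ sends $F^0_p$ into $\cS(G_p)$. We use induction on the weight and on $p$, the case of weight $0$ being clear. Let $v\in F^0_p$ have positive weight and type $\nu$.

If $\ct\nu>\ct\tau$, then $v\in\sum y_iF^0_{p-1}+F^0_{p-1}$ by property (ii) of $B(\tau)$. So the claim follows by induction.

Suppose $\ct\nu\le\ct\tau$. By induction, the image of $v$ in $\cS(V^k/G_p)$ is killed by the $t_i$. It is therefore a $\g$-map $(\C^N)^{\otimes n}\to(V^k/G_p)^{\uu}$. If it is nonzero, then $\nu$ has at most $N$ rows, so $\nu\trianglerighteq\tau$ and hence $\nu=\tau$. The map then takes values in $(V^k/G_p)^{\g[t]}$. This space vanishes in positive weights by the definition of $G$. The claim is proved.

Now suppose that $F_pV/\RR_p\ne0$, and let $h_0$ be its lowest weight. Take $r$ large. By Propositions \ref{bridge} and \ref{gen} and the claim, in weight $h_0$ we have
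\[
\cS(F_pV)=F_pL=\text{the image of }F^0_p\subset\cS(\RR_p).
\]
So $\cS(F_pV/\RR_p)_{h_0}=0$ by exactness. But the weight $h_0$ part of $F_pV/\RR_p$ is killed by $\uu$, and its irreducible summands occur in $(\C^N)^{\otimes Nr}$ for large $r$. Hence $\cS(F_pV/\RR_p)_{h_0}\ne0$. This contradiction shows that $\RR=F$, and Theorem \ref{t2} is proved. \qed

\begin{thebibliography}{99}

\bibitem{ABLR} Arabi Ardehali A., Beem C., Lemos M., Rastelli L., Graded unitarity in the SCFT/VOA correspondence, arXiv:2507.23781.

\bibitem{BG} Beem C., Garner N., On the semi-infinite cohomology of graded-unitary vertex algebras, arXiv:2509.10364.

\bibitem{BK} Beem C., Kulkarni H., Towards a classification of graded unitary $\mathcal W_3$ algebras, arXiv:2602.15944.

\bibitem{B+} Beem C., Lemos M., Liendo P., Peelaers W., Rastelli L., van Rees B.C., Infinite chiral symmetry in four dimensions, \emph{Comm. Math. Phys.} \textbf{336} (2015), 1359--1433.

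\bibitem{DV} Davis D., Vilonen K., Mixed Hodge modules and real groups, arXiv:2202.08797.

\bibitem{E} Etingof P., On some special cases of Gaiotto's positivity conjecture, \emph{SIGMA} \textbf{20} (2024), 063, arXiv:2402.17174.

\bibitem{EGL} Etingof P., Gorsky E., Losev I., Representations of rational Cherednik algebras with minimal support and torus knots, \emph{Adv. Math.} \textbf{277} (2015), 124--180.

\bibitem{G} Gaiotto D., Sphere quantization of Higgs and Coulomb branches and analytic symplectic duality, arXiv:2307.12396.

\bibitem{GP} Garsia A.M., Procesi C., On certain graded $S_n$-modules and the $q$-Kostka polynomials, \emph{Adv. Math.} \textbf{94} (1992), 82--138.

\bibitem{H1} Haiman M., Macdonald polynomials and geometry, in New Perspectives in Algebraic Combinatorics, \emph{Math. Sci. Res. Inst. Publ.}, Vol.~38, Cambridge University Press, 1999, 207--254.

\bibitem{H2} Haiman M., Hilbert schemes, polygraphs and the Macdonald positivity conjecture, \emph{J. Amer. Math. Soc.} \textbf{14} (2001), 941--1006.

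\bibitem{KW} Kac V.G., Wakimoto M., A remark on boundary level admissible representations, \emph{C.~R.~Math. Acad. Sci. Paris} \textbf{355} (2017), 128--132.

\bibitem{Ko} Kostant B., On Macdonald's $\eta$-function formula, the Laplacian and generalized exponents, \emph{Adv. Math.} \textbf{20} (1976), 179--212.

\bibitem{Kul} Kulkarni H., Graded unitarity constraints on simply-laced affine Kac--Moody algebras, arXiv:2611.17403.

\bibitem{Kum} Kumar S., Kac--Moody groups, their flag varieties and representation theory, \emph{Progr. Math.}, Vol.~204, Birkh\"auser, 2002.

\bibitem{Ma} Ma X., Rational Cherednik algebras and torus knot invariants, arXiv:2407.00971.

\bibitem{Mu} Musta\c t\u a M., Jet schemes of locally complete intersection canonical singularities (with an appendix by D.~Eisenbud and E.~Frenkel), \emph{Invent. Math.} \textbf{145} (2001), 397--424.

\bibitem{N} Nakajima H., Lectures on Hilbert schemes of points on surfaces, \emph{Univ. Lecture Ser.}, Vol.~18, American Mathematical Society, 1999.

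\bibitem{OY} Oblomkov A., Yun Z., The cohomology ring of certain compactified Jacobians, arXiv:1710.05391.

\bibitem{SV} Schmid W., Vilonen K., Hodge theory and unitary representations of reductive Lie groups, arXiv:1206.5547.

\bibitem{Su} Suzuki T., Double affine Hecke algebras, conformal coinvariants and Kostka polynomials, \emph{C.~R.~Math. Acad. Sci. Paris} \textbf{343} (2006), 383--386.

\bibitem{VV} Varagnolo M., Vasserot E., Cyclotomic double affine Hecke algebras and affine parabolic category $\mathcal O$, \emph{Adv. Math.} \textbf{225} (2010), 1523--1588.

\bibitem{Wi} Wilcox S., Supports of representations of the rational Cherednik algebra of type $A$, \emph{Adv. Math.} \textbf{314} (2017), 426--492.

\bibitem{XYY} Xie D., Yan W., Yau S.-T., Chiral algebra of the Argyres--Douglas theory from M5 branes, arXiv:1604.02155.

\end{thebibliography}

\end{document}
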